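\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{col}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\twoone}{II$_1$ }
\newcommand{\Ktop}{K^{\mathrm{top}}}
\newcommand{\botimes}{\mathbin{\overline{\otimes}}}

\begin{document}

\title{Failure of the Baum--Connes conjecture localised at the unit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By comparing traces along a tower of hyperbolic groups, we construct a finitely presented torsion-free group whose Baum--Connes assembly map localised at the unit element is not surjective. This disproves the $\tau$-Baum--Connes conjecture of Antonini, Azzali and Skandalis with trivial coefficients.
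\end{abstract}
\maketitle

\section{Introduction}

In 2020, Antonini, Azzali and Skandalis \cite{AAS20} proposed a localised form of the Baum--Connes conjecture \cite{BCH94}. One passes to coefficients in arbitrarily large \twoone factors \cite{AAS16}, and then cuts both sides of the assembly map by an idempotent $[\tau]$ coming from the canonical trace of the group. The \emph{$\tau$-Baum--Connes conjecture} asserts that the resulting map $\mu_\tau$ is bijective. It follows from the Baum--Connes conjecture with coefficients, and it still implies the strong Novikov conjecture. Moreover, its right hand side is functorial in the group and does not distinguish the full from the reduced completion. For general coefficient algebras it is defeated by the examples of Higson, Lafforgue and Skandalis \cite{HLS02}, as was observed in \cite{AAS20}. Those examples depend on an ideal in the coefficient algebra, and to our knowledge the conjecture for the group $C^\ast$-algebra itself has remained open. We disprove it here: \emph{there is a finitely presented torsion-free group $H$ for which the cokernel of $\mu_\tau$, with trivial coefficients, contains a free abelian group of rank $2^{\aleph_0}$} (Corollary \ref{col: main}).

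We start from a group $\Gamma$ containing expanders, as constructed by Gromov \cite{Gro03} and Osajda \cite{Osa20}. A \twoone factor has room for the adjacency matrices of all these graphs at once, and this yields a projection in $C^\ast_r(\Gamma)\otimes R$, where $R$ is the hyperfinite \twoone factor. Projections of this kind appear in \cite{HLS02} and in Ozawa's work on the failure of $K$-exactness \cite{Oza03}, where they are detected in quotients of the coefficient algebra. A \twoone factor has no quotients to use, and our class has to survive every enlargement of the factor. We therefore keep the factor fixed and move the group. The projection lifts to the hyperbolic groups approximating $\Gamma$, and the traces of these lifts never stabilise, whereas they do stabilise for assembled classes. Comparing a trace with a lifted trace is an idea of Higson \cite{Hig99}, developed in coarse geometry by Willett and Yu \cite{WY12}. The lifting uses operator norm localisation \cite{CTWY08}, and lifts to hyperbolic approximants were used to study the ordinary conjecture by Finn-Sell \cite{FS19}. Higman's rope trick \cite{Hig61} then provides the finite presentation. We stress that a failure of the ordinary conjecture would not by itself contradict the localised one, and that we use no such failure without coefficients. In fact the trace is integral on $K_0(C^\ast_r(\Gamma))$. We make no claim about the injectivity of $\mu_\tau$.

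\section{Proof of main result}

Groups are countable and discrete, and $\otimes$ is the minimal tensor product. All \twoone factors have separable predual and carry the trivial group action, and embeddings between them are unital. Canonical tracial states are denoted by $\tau$. For a group $\Lambda$ and a $C^\ast$-algebra $D$ with trivial action, we write
\[
\mu_\Lambda^D:\Ktop_\ast(\Lambda;D)\to K_\ast(C^\ast_r(\Lambda)\otimes D)
\]
for the assembly map. Both sides are the inductive limits of the corresponding groups for the separable subalgebras of $D$. Hence the permanence results quoted below apply when $D$ is a \twoone factor.

\begin{defn}[\cite{AAS16,AAS20}]\label{defn: tau}
Taking the inductive limit of the maps $\mu_\Lambda^N$ over all \twoone factors $N$ gives the assembly map with real coefficients,
\[
\mu_\R:\Ktop_{\ast,\R}(\Lambda)\to K_{\ast,\R}(C^\ast_r(\Lambda)).
\]
Let $N_\Lambda=L(\Lambda\ast\F_2)$, with canonical unitaries $u_g$, $g\in\Lambda$. This representation of $\Lambda$ defines an idempotent $[\tau]\in KK^\Lambda_\R(\C,\C)$, which acts on both sides of $\mu_\R$. On the right it acts through the homomorphisms
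\[
\delta:C^\ast_r(\Lambda)\otimes N\to C^\ast_r(\Lambda)\otimes(N_\Lambda\botimes N),\qquad \lambda_g\otimes a\mapsto\lambda_g\otimes u_g\otimes a.
\]
The range of $[\tau]$ is called the \emph{$\tau$-part}, and $\mu_\tau$ is the restriction of $\mu_\R$ to the $\tau$-parts.
\end{defn}

It is thus enough to find classes that are fixed by $[\tau]$ and lie outside the range of $\mu_\Lambda^N$ for every $N$. For torsion-free groups this range is easy to describe.

\begin{lem}\label{lem: products}
If $\Lambda$ is torsion-free and $N$ is a \twoone factor, then the range of $\mu_\Lambda^N$ in degree $0$ is contained in the subgroup generated by the classes $[e\otimes q]$, where $e$ is a projection in a matrix algebra over $C^\ast_r(\Lambda)$ and $q\in N$ is a projection.
\end{lem}

\begin{proof}
We have $\Ktop_\ast(\Lambda;N)=\varinjlim_Z KK_\ast(C(Z),N)$, where $Z$ runs over the finite subcomplexes of $B\Lambda$. Since $K_0(N)=\R$ is torsion-free, the external product
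\[
K_\ast(Z)\otimes K_0(N)\to KK_\ast(C(Z),N)
\]
is a map of homology theories on finite complexes. It is an isomorphism for a point because $K_1(N)=0$, and hence for all $Z$. Finally, $K_0(N)$ is generated by projections $q\in N$, and $\mu^N_\Lambda(y\otimes[q])=\mu^\C_\Lambda(y)\otimes[q]$ by naturality in the coefficients.
\end{proof}

We now turn to the group. Let $S$ be a finite set and $F$ the free group on $S$. A \emph{labelling} of a graph assigns a letter $\ell(e)\in S\cup S^{-1}$ to each directed edge $e$, with the reversed edge receiving the inverse letter. We write $o(e)$ and $t(e)$ for the origin and terminus of $e$. The labelling is \emph{reduced} if edges with the same origin have different labels. For a family $\mathcal X$ of labelled graphs, $G(\mathcal X)$ is the quotient of $F$ by the normal closure of the labels of all closed paths. Put $\beta=\sqrt5/3$. The geometric input we need is the following.

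\begin{thm}\label{thm: input}
There are a finite set $S$ and an algorithm listing an infinite sequence of finite, connected, simple, $6$-regular graphs with reduced labellings, whose girths tend to infinity, with the following properties.
\begin{enumerate}
\item The normalised adjacency matrix of each graph has spectrum contained in $[-1,\beta]\cup\{1\}$.
\item For each subfamily $\mathcal X$, the group $G(\mathcal X)$ is torsion-free. It is hyperbolic if $\mathcal X$ is finite.
\item If $X\in\mathcal X$, the label of any path in $X$ from $x$ to $x'$ has word length $d_X(x,x')$ in $G(\mathcal X)$.
\item Every nonempty cyclically reduced word that is trivial in $G(\mathcal X)$ has a cyclic permutation containing, as a subword, more than half of the label of a simple closed path in a member of $\mathcal X$.
\end{enumerate}
\end{thm}

Here one takes a subsequence of the $6$-regular Ramanujan graphs of \cite{LPS88}, whose diameters are bounded by a fixed multiple of their girths. By \cite[Theorem 1]{Osa20} they admit a $C'(1/24)$ labelling over a finite alphabet. That proof labels the graphs one at a time, so the labelling can be found by successive finite searches. Statements (2)--(4) are the basic facts of graphical small cancellation theory \cite{Oll06,Gru15,Osa20}. The algorithm matters only for the passage to a finitely presented group.

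We choose a sparse subsequence $X_1,X_2,\dots$ of increasing girth as follows. Suppose that $X_1,\dots,X_k$ have been chosen, and put $\Gamma_k=G(X_1,\dots,X_k)$. Hyperbolic groups have property A \cite[Section 5.3]{BO08}. So there are an integer $r_k\geq k$ and nonnegative unit vectors $\xi_h\in\ell^2(\Gamma_k)$, $h\in\Gamma_k$, such that
\begin{equation}\label{eq: A}
\xi_h(z)=0\ \text{ if }|hz^{-1}|>r_k,\qquad \langle\xi_g,\xi_h\rangle\geq1-\tfrac1k\ \text{ if }|gh^{-1}|\leq k.
\end{equation}
Let $X_{k+1}$ be the next graph on the list whose girth exceeds both $6r_k$ and the girth of $X_k$. Set $\Gamma=\Gamma_\infty=G(X_1,X_2,\dots)$.

The construction of the $\xi_h$ in \cite{BO08}, by averaging over geodesic rays, gives a radius $r_k$ computable from $k$, $|S|$ and a hyperbolicity constant of $\Gamma_k$. Such a constant is computable from a finite presentation \cite{Pap96}. We use these values of $r_k$, so that $\Gamma$ is recursively presented.

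\begin{lem}\label{lem: short words}
A word of length at most $3r_k$ that is trivial in $\Gamma$ is trivial in $\Gamma_k$.
\end{lem}

\begin{proof}
We induct on the length, and may assume that the word is nonempty and cyclically reduced. By Theorem \ref{thm: input}(4), after a cyclic permutation it contains more than half of the label of a simple closed path in some $X_n$. This path has length less than $6r_k$, so $n\leq k$. Replacing the subword by the label of the complementary path shortens the word and does not change its value in $\Gamma_k$.
\end{proof}

Let $D$ be a unital $C^\ast$-algebra, and let $a=\sum_w w\otimes a_w$ be an element of the algebraic tensor product $\C[F]\odot D$. Put $\|a\|_1=\sum_w\|a_w\|$, and let $a^{(k)}$ be the image of $a$ in $C^\ast_r(\Gamma_k)\otimes D$, for $1\leq k\leq\infty$. Let $B_k\subset\Gamma_k$ be the ball of radius $r_k$ about the identity, and $P_k$ the projection onto $\ell^2(B_k)$.

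\begin{lem}\label{lem: localisation}
If $a$ is supported on words of length at most $k<\infty$, then
\[
\|a^{(k)}\|\leq\|P_ka^{(k)}P_k\|+\tfrac1k\|a\|_1\leq\|a^{(\infty)}\|+\tfrac1k\|a\|_1.
\]
\end{lem}

\begin{proof}
Define an isometry $V:\ell^2(\Gamma_k)\to\ell^2(\Gamma_k)\otimes\ell^2(\Gamma_k)$ by $V\delta_h=\delta_h\otimes\xi_h$. Then
\[
V^\ast(\lambda_w\otimes1)V\delta_h=\langle\xi_h,\xi_{wh}\rangle\delta_{wh}.
\]
By \eqref{eq: A}, the operator $b=\sum_wV^\ast(\lambda_w\otimes1)V\otimes a_w$ is therefore within $\|a\|_1/k$ of $a^{(k)}$. The range of $V$ lies in $\bigoplus_z\ell^2(B_kz)\otimes\delta_z$. Hence $\|b\|$ is at most the supremum of the norms of the compressions of $a^{(k)}$ to the sets $B_kz$. Right translations commute with $a^{(k)}$, so these norms all equal $\|P_ka^{(k)}P_k\|$. This proves the first inequality.

For $g,h\in B_k$, the $(g,h)$ entry of $P_ka^{(k)}P_k$ is the sum of the $a_w$ with $wh=g$ in $\Gamma_k$. By Lemma \ref{lem: short words}, $B_k$ injects into $\Gamma$, and each such equation holds in $\Gamma_k$ if and only if it holds in $\Gamma$. So $P_ka^{(k)}P_k$ is also a compression of $a^{(\infty)}$.
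\end{proof}

Letting $k$ tend to infinity gives the lifting map.

\begin{col}\label{col: lifting}
For every unital $C^\ast$-algebra $D$, the assignment $a^{(\infty)}\mapsto(a^{(k)})_k$ extends to a $\ast$-homomorphism, natural in $D$,
\[
\Theta_D:C^\ast_r(\Gamma)\otimes D\to\prod_k\big(C^\ast_r(\Gamma_k)\otimes D\big)\Big/\bigoplus_k\big(C^\ast_r(\Gamma_k)\otimes D\big).
\]
\end{col}

\begin{defn}\label{defn: T}
Let $\mathcal V$ be the group of real sequences, two sequences being identified if they are eventually \emph{equal}. Let $N$ be a \twoone factor and $p$ a projection in a matrix algebra over $C^\ast_r(\Gamma)\otimes N$. Lift $\Theta_N(p)$ to a sequence of projections $(p_k)_k$, and put
\[
T([p])=\big((\mathrm{Tr}\otimes\tau\otimes\tau)(p_k)\big)_k\in\mathcal V.
\]
Two lifts of the same projection, or of equivalent projections, are eventually equivalent. Thus $T$ defines a homomorphism $K_0(C^\ast_r(\Gamma)\otimes N)\to\mathcal V$. Embeddings of \twoone factors preserve the trace, so $T$ is unchanged when $N$ is enlarged.
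\end{defn}

\begin{lem}\label{lem: constant}
For every \twoone factor $N$ and every $x$ in the range of $\mu^N_\Gamma$ in degree $0$, the sequence $T(x)$ is eventually constant.
\end{lem}

\begin{proof}
By Lemma \ref{lem: products} we need only consider $x=[e\otimes q]$. Lift $\Theta_\C(e)$ to projections $e_k$ over $C^\ast_r(\Gamma_k)$, and put $m_k=(\mathrm{Tr}\otimes\tau)(e_k)$. Then $(e_k\otimes q)_k$ lifts $\Theta_N(e\otimes q)$, so $T(x)=(m_k\tau(q))_k$.

For $a\in\C[F]$ we have $\tau(a^{(k)})=\tau(a^{(\infty)})$ for all large $k$. By density, $m_k\to(\mathrm{Tr}\otimes\tau)(e)$. On the other hand, the trace is integer valued on $K_0$ of the reduced $C^\ast$-algebra of a torsion-free hyperbolic group \cite{MY02,Pus02}. So $(m_k)$ is a convergent sequence of integers.
\end{proof}

Note that this proof also shows that the trace is integer valued on $K_0(C^\ast_r(\Gamma))$.

Next we construct the projections. Choose orthogonal projections $q_n\in R$ with $\tau(q_n)=2^{-n}$. In $q_nRq_n$ choose matrix units $E_{x,x'}$, indexed by the vertices of $X_n$, with $\sum_xE_{x,x}=q_n$. Each $E_{x,x}$ then has trace $c_n=2^{-n}/|X_n|$. For $s\in S\cup S^{-1}$, let $v_{s,n}$ be the sum of the $E_{o(e),t(e)}$ over the directed edges $e$ of $X_n$ labelled $s$. This is a partial isometry because the labelling is reduced, and $v_{s,n}^\ast=v_{s^{-1},n}$. For $I\subset\N$ define the self-adjoint element
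\[
A_I=\frac16\sum_{s\in S\cup S^{-1}}s\otimes\sum_{n\in I}v_{s,n}\in\C[F]\odot R,
\]
where the inner sum converges strongly. Write $A_n=A_{\{n\}}$. Then $A_I^{(k)}$ is block diagonal with respect to the projections $1\otimes q_n$. Its blocks are $A_n^{(k)}$ for $n\in I$ and $0$ otherwise. Fix a continuous real function $f$ that vanishes on $(-\infty,9/10]$ and has $f(1)=1$.

\begin{lem}\label{lem: blocks}
\leavevmode
\begin{enumerate}
\item If $n\leq k\leq\infty$, then $A_n^{(k)}$ has spectrum in $[-1,\beta]\cup\{1\}$, and $f(A_n^{(k)})$ is a projection of trace $c_n$.
\item If $3|S|\leq k<n$, then $f(A_n^{(k)})=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix a base vertex of $X_n$. Let $g_x\in\Gamma_k$ be the label of any path from it to $x$. This is well defined since $n\leq k$, and
\begin{equation}\label{eq: gauge}
\ell(e)=g_{o(e)}^{-1}g_{t(e)}\quad\text{in }\Gamma_k
\end{equation}
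for every edge $e$. With $U=\sum_x\lambda_{g_x}\otimes E_{x,x}$ we obtain $A_n^{(k)}=U^\ast(1\otimes\overline A_n)U$, where $\overline A_n\in q_nRq_n$ is the normalised adjacency matrix of $X_n$. Now apply Theorem \ref{thm: input}(1). The eigenvalue $1$ of $\overline A_n$ is simple, as $X_n$ is connected.

(2) Regard $A_n$ as having coefficients in the matrix algebra spanned by the $E_{x,x'}$. Then $6P_kA_n^{(k)}P_k$ is the adjacency matrix of a graph $Y$ with vertex set $B_k\times X_n$. In this graph $(h,t(e))$ is joined to $(\ell(e)h,o(e))$ whenever both $h$ and $\ell(e)h$ lie in $B_k$. The projection $Y\to X_n$ is injective on the neighbours of each vertex, so $Y$ has degree at most $6$.

We claim that $Y$ is a forest. Take the elements $g_x\in\Gamma$ from part (1) with $k=\infty$. By \eqref{eq: gauge}, the element $g_xh\in\Gamma$ is constant as $(h,x)$ runs over a component of $Y$. So if $(h,x)$ and $(h',x')$ lie in the same component, then $g_x^{-1}g_{x'}=hh'^{-1}$ has length at most $2r_k$ in $\Gamma$. By Theorem \ref{thm: input}(3), $d_{X_n}(x,x')\leq2r_k$. Each component therefore projects into a ball of radius $2r_k$ in $X_n$. This ball spans a tree, because $X_n$ has girth greater than $6r_k$. A cycle in $Y$ would project to a closed non-backtracking path in that tree, which is impossible.

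The adjacency matrix of a forest of degree at most $6$ has norm at most $2\sqrt5$. Since $\|A_n\|_1\leq|S|/3$, Lemma \ref{lem: localisation} gives
\[
\|A_n^{(k)}\|\leq\beta+\frac{|S|}{3k}\leq\beta+\frac19<\frac9{10}.\qedhere
\]
\end{proof}

By part (1), $A_I^{(\infty)}$ has spectrum in $[-1,\beta]\cup\{1\}$. Hence
\[
p_I=f(A_I^{(\infty)})\in C^\ast_r(\Gamma)\otimes R
\]
is a projection. Fix a family $\mathcal I$ of $2^{\aleph_0}$ infinite subsets of $\N$ with pairwise finite intersections.

\begin{thm}\label{thm: Gamma}
Let $x=\sum_jm_j[p_{I_j}]$ be a finite integer combination, with the $I_j\in\mathcal I$ distinct and some $m_j\neq0$. For every \twoone factor $N\supset R$, the image of $x$ in $K_0(C^\ast_r(\Gamma)\otimes N)$ is outside the range of $\mu^N_\Gamma$.
\end{thm}

\begin{proof}
Since $\Theta_R$ is a $\ast$-homomorphism, $\Theta_R(p_I)$ is represented by $(f(A_I^{(k)}))_k$. By Lemma \ref{lem: blocks}, for large $k$ the $k$-th term is a projection of trace $\sum_{n\in I,\,n\leq k}c_n$. Hence, for large $k$,
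\[
T(x)_k-T(x)_{k-1}=c_k\sum_jm_j1_{I_j}(k).
\]
If $m_j\neq0$, this is nonzero for all sufficiently large $k\in I_j$. So $T(x)$ is not eventually constant. As $T$ is unchanged by enlarging the factor, Lemma \ref{lem: constant} finishes the proof.
\end{proof}

These classes are not lost on localising at the unit, in $\Gamma$ or in any larger group.

\begin{lem}\label{lem: tau part}
If $\Gamma\leq\Lambda$, then the class of $p_I$ in $K_{0,\R}(C^\ast_r(\Lambda))$ is fixed by $[\tau]$.
\end{lem}

\begin{proof}
Take $g_x\in\Gamma$ satisfying \eqref{eq: gauge} for all the graphs $X_n$. The strongly convergent sum
\[
W=\sum_n\sum_{x\in X_n}u_{g_x}\otimes E_{x,x}
\]
is a unitary in $N_\Lambda\botimes R$, and $W^\ast(1\otimes v_{s,n})W=u_s\otimes v_{s,n}$. Consequently $1\otimes W$ conjugates the image of $A_I^{(\infty)}$ under the inclusion $R=1\otimes R\subset N_\Lambda\botimes R$ to $\delta(A_I^{(\infty)})$. Applying $f$ gives the same statement for $p_I$.
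\end{proof}

At this point $\Gamma$ is already a finitely generated counterexample. To reach a finitely presented one, let $J$ be the kernel of $F\to\Gamma$, and let $L=F\ast_J\overline F$ be the double of $F$ along $J$. Let $\phi:L\to\Gamma$ be the homomorphism that is the quotient map on $F$ and is trivial on $\overline F$. The group $L$ is finitely generated, recursively presented and torsion-free. So it embeds in a finitely presented torsion-free group $E$, by the torsion-preserving form of Higman's theorem \cite{Hig61,Chi14}. Put $P=\Gamma\times E$, and form the HNN extension
\[
H=\big\langle P,t\ \big|\ t(1,l)t^{-1}=(\phi(l),l),\ l\in L\big\rangle.
\]
It is torsion-free and contains $\Gamma$. We include Higman's argument for the next lemma.

\begin{lem}\label{lem: rope}
The group $H$ is finitely presented.
\end{lem}

\begin{proof}
Let $S$ and $\overline S$ be the generators of $L$, written as words in the generators of $E$. Let $S'$ be a copy of $S$ generating $\Gamma$. Then $H$ is presented by a finite presentation of $E$, the commutators of $S'$ with the generators of $E$, the relations
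\[
tst^{-1}=s's,\qquad t\overline st^{-1}=\overline s\qquad(s\in S),
\]
and the relations $w(S')=1$ for $w\in J$. The last family is redundant. Indeed, $w(S)=w(\overline S)$ holds in $E$, and conjugating by $t$ gives $w(S')w(S)=w(\overline S)$.
\end{proof}

We shall transport the obstruction to $H$ by means of the following known results.

\begin{thm}\label{thm: permanence}
Let $D$ be a $C^\ast$-algebra with trivial action.
\begin{enumerate}
\item \emph{(\cite{Pim86,OO01})} If $H$ is an HNN extension of $P$ along $L$, there is an exact sequence
\[
\mathcal K_0(L)\to\mathcal K_0(P)\xrightarrow{\ \iota\ }\mathcal K_0(H)\xrightarrow{\ \partial\ }\mathcal K_1(L),
\]
both for $\mathcal K_\ast=\Ktop_\ast(\,\cdot\,;D)$ and for $\mathcal K_\ast=K_\ast(C^\ast_r(\,\cdot\,)\otimes D)$. The map $\iota$ is induced by inclusion, and the assembly maps intertwine the two sequences.
\item \emph{(\cite{OO01})} An amalgamated free product of free groups satisfies the Baum--Connes conjecture with coefficients.
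\item \emph{(\cite{CE01})} The map $\mu^D_{\Gamma\times E}$ factors through $\mu_\Gamma^{C^\ast_r(E)\otimes D}$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm: H}
Let $x$ be as in Theorem \ref{thm: Gamma}. For every \twoone factor $N\supset R$, the image of $x$ in $K_0(C^\ast_r(H)\otimes N)$ is outside the range of $\mu^N_H$.
\end{thm}

\begin{proof}
Let $x_P$ be the image of $x$ in $K_0(C^\ast_r(P)\otimes N)$, and suppose that $\iota(x_P)=\mu_H^N(y)$. By Theorem \ref{thm: permanence}(2), $\mu_L^N$ is bijective. Since $\mu^N_L(\partial y)=\partial\iota(x_P)=0$, we have $\partial y=0$. So $y=\iota(y')$ for some $y'\in\Ktop_0(P;N)$. Then $x_P-\mu^N_P(y')$ is killed by $\iota$, and so comes from $K_0(C^\ast_r(L)\otimes N)$. As $\mu_L^N$ is surjective, this difference lies in the range of $\mu_P^N$. Hence so does $x_P$.

By Theorem \ref{thm: permanence}(3), $x_P$ is then in the range of $\mu_\Gamma^{C^\ast_r(E)\otimes N}$. Now embed $C^\ast_r(E)\otimes N$ in the \twoone factor $N'=N_E\botimes N$. By naturality in the coefficients, the image of $x$ under $R\subset1\otimes N\subset N'$ lies in the range of $\mu_\Gamma^{N'}$. This contradicts Theorem \ref{thm: Gamma}.
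\end{proof}

\begin{rmk}
Changing the completion does not help. Let $C^\ast_\nu(H)$ be any group $C^\ast$-algebra between the full and the reduced one. By Fell absorption, $\delta$ lifts to a homomorphism into $C^\ast_\nu(H)\otimes(N_H\botimes R)$. So the classes $[\delta(p_I)]$ lift to $K_{0,\R}(C^\ast_\nu(H))$. By Lemma \ref{lem: tau part} and Theorem \ref{thm: H}, no nontrivial integer combination of these lifts is assembled.
\end{rmk}

If a class coming from $K_0(C^\ast_r(H)\otimes R)$ lies in the range of $\mu_\R$, then it lies in the range of $\mu_H^N$ for some $N\supset R$, by the definition of the inductive limit. Lemma \ref{lem: tau part}, Lemma \ref{lem: rope} and Theorem \ref{thm: H} therefore give our main result.

\begin{col}\label{col: main}
The group $H$ is finitely presented and torsion-free. The classes $[p_I]$, $I\in\mathcal I$, freely generate an abelian subgroup of the $\tau$-part of $K_{0,\R}(C^\ast_r(H))$ that meets the range of $\mu_\tau$ trivially. In particular, the $\tau$-Baum--Connes conjecture with trivial coefficients is false.
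\end{col}

\end{document}
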